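# The Brezis–Nirenberg problem on arbitrary domains: existence and unbounded multiplicity for all large λ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta u=\lambda u+u^5$ has a nontrivial solution in $H^1_0(\Omega)$ for every bounded open set $\Omega\subset\mathbb R^3$ and every $\lambda\ge C\lambda_1(\Omega)$, where $C$ is an absolute constant. On general three-dimensional domains, solutions were previously known only for $\lambda$ in certain left neighbourhoods of the eigenvalues. We also prove that in every dimension $N\ge3$ the number of solutions of the Brezis–Nirenberg problem tends to infinity with $\lambda$. On Lipschitz domains it grows at least like a power of $\lambda$. The proofs work above the compactness threshold, by bounding the Morse index that a loss of compactness can carry away.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge3$, be a nonempty bounded open set with first Dirichlet eigenvalue $\lambda_1(\Omega)$. The Brezis–Nirenberg problem is

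$$-\Delta u=\lambda u+|u|^{\frac4{N-2}}u,\qquad u\in H^1_0(\Omega).\tag{BN}$$

Let $\mathcal N(\lambda)\in\{0,1,\dots,\infty\}$ be the number of pairs $\pm u$ of nontrivial weak solutions. If $\Omega$ is connected and $\lambda\ge\lambda_1$, all these solutions change sign.

### 1.1. Previous results

**Dimension three.** Brezis and Nirenberg [BN] found positive solutions for $\lambda$ in a left neighbourhood of $\lambda_1$. For $\lambda\ge\lambda_1$ there are two results on general domains.

* Cerami, Fortunato and Struwe [CFS] proved, for all $N\ge3$, that $\mathcal N(\lambda)$ is at least the number of eigenvalues in $(\lambda,\lambda+S|\Omega|^{-2/N})$. Here $S$ is the Sobolev constant.
* Cheikh Ali and Premoselli [CP] record existence for $N=3$ and $\lambda\ge\lambda_1$ on a general smooth domain as an open problem. They solve it when $\lambda$ is not an eigenvalue and the Green function of $-\Delta-\lambda$ has positive mass at some point. This condition again describes a left neighbourhood of each eigenvalue.

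These neighbourhoods are not known to cover a half-line. For instance, [CFS] would require bounded gaps between eigenvalues, whereas Weyl's law with remainder $O(\lambda^{(N-1)/2})$ only bounds the gaps by $O(\sqrt\lambda)$.

More is known on symmetric domains. Fortunato and Jannelli [FJ] treat boxes with $\lambda$ large. Sun, Wei and Yang [SWY] obtain infinitely many solutions in the ball for every $\lambda>0$.

**Higher dimensions.** For $N\ge4$ and smooth $\Omega$, a nontrivial solution exists for every $\lambda>0$ [BN, CFP, CW, HLWW]. The last case, $N=4$ with $\lambda$ an arbitrary eigenvalue, is treated in the 2026 preprint [HLWW]. For $N\ge7$ there are infinitely many solutions [DS].

For $N=4,5,6$ and $\lambda\ge\lambda_1$, the best general bound apart from [CFS] is $\mathcal N(\lambda)\ge(N+1)/2$. It is due to Clapp and Weth [CW] when $\lambda$ is not an eigenvalue. Chen, Shioji and Zou [CSZ] included the eigenvalues when $N\ge5$.

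Weyl's law and [CFS] give $\limsup_{\lambda\to\infty}\mathcal N(\lambda)=\infty$. To my knowledge, it was not known on general domains whether $\liminf_{\lambda\to\infty}\mathcal N(\lambda)$ is positive for $N=3$, or whether it is infinite for $3\le N\le6$. We answer both questions.

### 1.2. New results

**Theorem 1.** *For each $N\ge3$ there is a constant $C_N$ with the following property. For every nonempty bounded open set $\Omega\subset\mathbb R^N$ and every $\lambda\ge C_N\lambda_1(\Omega)$, problem (BN) has a solution with*

$$0<\int_\Omega|u|^{\frac{2N}{N-2}}\le C_N.$$

The main case is $N=3$. No symmetry or regularity of $\Omega$ is assumed, and $\lambda$ may be an eigenvalue.

The second theorem also covers the fractional and polyharmonic Dirichlet problems. Let $s\in(0,1)\cup\mathbb N$ and $N>2s$, and put

$$p=\frac{2N}{N-2s},\qquad \nu=\frac N{2s}=\frac p{p-2}>1 .$$

Let $H$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|u\|^2=\int_{\mathbb R^N}|\xi|^{2s}|\hat u|^2d\xi$, where the Fourier transform is unitary. We look for $u\in H$ such that

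$$\langle u,\varphi\rangle=\int_\Omega(\lambda u+|u|^{p-2}u)\varphi\qquad\text{for all }\varphi\in H.\tag{1}$$

For $s=1$ this is (BN). For $0<s<1$ and $N<4s$, existence for large $\lambda$ outside the spectrum is studied in [SV].

**Theorem 2.** *Let $\Omega$ be any nonempty bounded open set. There are numbers $\varepsilon_0>\varepsilon_1>\dots>0$ and $\Lambda_1,\Lambda_2,\dots$ such that, for each $i\ge1$ and every $\lambda\ge\Lambda_i$, problem (1) has a solution with*

$$\varepsilon_i\lambda^\nu\le\int_\Omega|u|^p<\varepsilon_{i-1}\lambda^\nu .$$

*In particular, for (BN) in every dimension $N\ge3$, we have $\mathcal N(\lambda)\to\infty$ as $\lambda\to\infty$.*

**Theorem 3.** *Let $\Omega\subset\mathbb R^N$ be a bounded Lipschitz domain. There is $c>0$ such that, for all sufficiently large $\lambda$, problem (BN) satisfies*

$$\mathcal N(\lambda)\ge c\,\frac{\lambda^{1/6}}{\log\lambda}\quad\text{if }N=3,\qquad\qquad \mathcal N(\lambda)\ge c\,\frac{\lambda^{1/4}}{(\log\lambda)^{N/2}}\quad\text{if }N\ge4.$$

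Theorem 1 settles the existence problem recorded in [CP] outside the bounded range $1\le\lambda/\lambda_1<C_3$. We do not settle that range. We also do not prove that there are infinitely many solutions for a fixed $\lambda$, which is asked in [SWY] and [LVWW, Questions 2 and 4].

### 1.3. Method

The starting point is the compactness argument of Autuori, Fiscella and Pucci [AFP] for critical Kirchhoff problems with a superlinear term $\lambda f(x,u)$. They use the Brezis–Lieb lemma to reduce the loss of compactness to one scalar defect, which is bounded by the minimax level. The level tends to zero as $\lambda\to\infty$, and this forces the defect to vanish. No description of the bubbles is needed.

For the linear term $\lambda u$, the minimax levels are not known to become small. What does become small is the *level per unit of Morse index*. The eigenvalues in $(\lambda,(1+\delta)\lambda]$ supply about $\delta\lambda^\nu$ additional units of index, at a level of at most about $\delta^\nu\lambda^\nu$. We show that the index lost in a weak limit is at most a constant times the Brezis–Lieb defect. Since $\nu>1$, most of the additional index survives when $\delta$ is small. The weak limit is therefore nontrivial, whether or not compactness holds.

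Several other ideas are borrowed. Bahri and Lions [BaL] and Tanaka [Ta] combined Morse index bounds with semiclassical eigenvalue estimates in subcritical problems. Upper semicontinuity of index plus nullity under bubbling is a familiar theme in geometric analysis; see [DGR]. The choice of a cube in Section 5 is in the spirit of Lieb [Li]. The exponential conjugation in Section 6 goes back to Thomas [Th].

## 2. Notation and known tools

In Sections 2–4 we treat the general problem (1). Functions on $\Omega$ are extended by zero. They are real valued, except in (C) below and in the proof of Lemma 6. The space $H$ embeds continuously in $L^p(\Omega)$ and compactly in $L^2(\Omega)$. The exponents $\nu$ and $p/2$ are conjugate.

For $0\le V\in L^\nu(\Omega)$, define a nonnegative operator $T_V$ on $H$ by

$$\langle T_Vv,w\rangle=\int Vvw.$$

Hölder's inequality gives $\|T_V\|\le C\|V\|_\nu$. Approximating $V$ by bounded functions shows that $T_V$ is compact.

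Let $n(V)$ be the number of eigenvalues of $T_V$ that are $\ge1$, counted with multiplicity. Equivalently, $n(V)$ is the largest dimension of a subspace of $H$ on which $\|v\|^2\le\int Vv^2$. For a constant $\lambda$, the number $n(\lambda)$ counts the Dirichlet eigenvalues $\le\lambda$.

For $0<t<1$ we have

$$n(V_1+V_2)\le n\Big(\frac{V_1}{1-t}\Big)+n\Big(\frac{V_2}t\Big).\tag{2}$$

Indeed, every nonzero $v$ orthogonal to the eigenvectors counted on the right satisfies $\int V_1v^2<(1-t)\|v\|^2$ and $\int V_2v^2<t\|v\|^2$.

For $u\in H$ put

$$E(u)=\int|u|^p,\qquad V_u=(p-1)|u|^{p-2}.$$

The *Morse index* $m(u)$ is the number of eigenvalues of $T_{\lambda+V_u}$ that are $>1$. The *augmented index* is $m^*(u)=n(\lambda+V_u)$. Thus $m^*(u)-m(u)$ is the dimension of the kernel of the linearized equation, and $m^*(0)=n(\lambda)$.

Besides finite-dimensional Morse theory [M], we use three known results.

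**(BL) The Brezis–Lieb lemma** [BrL]. If $(f_j)$ is bounded in $L^\nu$ and $f_j\to f$ almost everywhere, then

$$\int|f_j-f|^\nu=\int|f_j|^\nu-\int|f|^\nu+o(1).$$

**(C) Cwikel's theorem** [Cw]. Let $\nu>1$ and $0\le G\in L^\nu(\mathbb R^N)$. Let $a$ be measurable and positive almost everywhere on $\mathbb R^N$, with

$$\Gamma(a):=\sup_{t>0}t^{-\nu}|\{a<t\}|<\infty .$$

Then $G^{1/2}a(-i\nabla)^{-1/2}$ is compact on $L^2(\mathbb R^N)$ and has at most $C_{N,\nu}\Gamma(a)\int G^\nu$ singular values $\ge1$. Hence, after imposing at most this many linear conditions on $f$, we have $\int G|f|^2<\int a|\hat f|^2$ whenever the right side is finite and nonzero.

Taking $a=|\xi|^{2s}$ gives the Cwikel–Lieb–Rozenblum inequality

$$n(V)\le L\int V^\nu,\qquad L=L(N,s).\tag{3}$$

We fix the constant

$$\Theta=L(p-1)^\nu,$$

which depends only on $N$ and $s$.

**(W) Weyl's law.** Let $\omega=(2\pi)^{-N}|B_1|$, where $B_1$ is the unit ball. On every bounded open set,

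$$n(\lambda)=(\omega|\Omega|+o(1))\lambda^\nu\qquad(\lambda\to\infty).\tag{4}$$

See [R] for integer $s$ and [G] for $0<s<1$. For $s=1$ and Lipschitz $\Omega$, Courant's remainder estimate holds (see [NS]):

$$n(\lambda)=\omega|\Omega|\lambda^{N/2}+O\big(\lambda^{(N-1)/2}\log\lambda\big).\tag{5}$$

## 3. The defect controls the loss of Morse index

**Proposition 4.** *Let $\lambda>0$ and $0\le W\in L^\nu(\Omega)$. Let $k$ be an integer with $n(\lambda)<k\le n(\lambda+W)$. Then (1) has a solution $u$, possibly zero, such that $E(u)\le\int W^\nu$ and*

$$m(u)\le k\le m^*(u)+\Theta\Big(\int W^\nu-E(u)\Big).\tag{6}$$

**Proof.** Write $q(v)=\|v\|^2-\lambda\int v^2$, and let $q(\cdot,\cdot)$ be the associated bilinear form. Since $k\le n(\lambda+W)$, there is a $k$-dimensional subspace $Y\subset H$ on which

$$q(v)\le\int Wv^2\le\|W\|_\nu\|v\|_p^2 .$$

Choose finite-dimensional spaces $Y\subsetneq X_1\subset X_2\subset\cdots$ whose union is dense in $H$. Since $p>2$, the quotient

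$$R(v)=q(v)/\|v\|_p^2$$

is a $C^2$ function on the real projective space $\mathbb P(X_j)$. It is at most $\|W\|_\nu$ on $\mathbb P(Y)$.

*Step 1: a finite-dimensional critical point.* Fix $j$. Choose smooth Morse functions $R_i\to R$ in $C^2(\mathbb P(X_j))$. Choose regular values $\rho_i$ of $R_i$ such that $\rho_i\to\|W\|_\nu$ and $\mathbb P(Y)\subset\{R_i\le\rho_i\}$.

The inclusion $\mathbb P(Y)\to\mathbb P(X_j)$ is nonzero on $\mathbb Z_2$-homology in degree $k-1$, and it factors through $\{R_i\le\rho_i\}$. So this sublevel set has nonzero homology in degree $k-1$. By Morse theory it contains a critical point of $R_i$ of index exactly $k-1$.

A subsequence of these points converges to a critical point $[v]$ of $R$ with

$$\sigma:=R(v)\le\|W\|_\nu.$$

The Hessians converge as well. Hence the Hessian of $R$ at $[v]$ has at most $k-1$ negative eigenvalues and at least $k-1$ nonpositive eigenvalues.

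*Step 2: the critical value is positive.* Normalize $\|v\|_p=1$. Criticality means that

$$q(v,z)=\sigma\int|v|^{p-2}vz\qquad(z\in X_j).$$

Let $Z=\{z\in X_j:\int|v|^{p-2}vz=0\}$, so that $X_j=\mathbb Rv\oplus Z$. For $z\in Z$, Taylor expansion gives

$$R(v+z)=\sigma+h(z)+o(\|z\|^2),\qquad h(z):=q(z)-(p-1)\sigma\int|v|^{p-2}z^2 .$$

By Step 1, $h\le0$ on a $(k-1)$-dimensional subspace $Z_0\subset Z$.

Suppose that $\sigma\le0$. Then $q\le h\le0$ on $Z_0$. Also $q(v)=\sigma\le0$, and $q(v,z)=0$ for $z\in Z_0$. So $q\le0$ on the $k$-dimensional space $\mathbb Rv\oplus Z_0$, contradicting $k>n(\lambda)$.

Thus $\sigma>0$. The function $u_j=\sigma^{1/(p-2)}v$ satisfies

$$q(u_j,z)=\int|u_j|^{p-2}u_jz\quad(z\in X_j),\qquad E(u_j)=\sigma^\nu\le\int W^\nu.\tag{7}$$

Put $V_j=V_{u_j}$. As a form on all of $X_j$,

$$h(z)=\|z\|^2-\int(\lambda+V_j)z^2.$$

We have $h(v)=(2-p)\sigma<0$, and $v$ is $h$-orthogonal to $Z$. Therefore this form has at most $k$ negative eigenvalues and at least $k$ nonpositive eigenvalues on $X_j$. In particular,

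$$k\le n(\lambda+V_j).\tag{8}$$

*Step 3: the weak limit.* By (7), $\|u_j\|^2=\lambda\|u_j\|_2^2+E(u_j)$. This is bounded, because $E(u_j)$ is bounded and $|\Omega|<\infty$. Pass to a subsequence such that $u_j\to u$ weakly in $H$ and almost everywhere.

A bounded sequence in $L^r$, $1<r<\infty$, that converges almost everywhere also converges weakly. Hence

$$|u_j|^{p-2}u_j\rightharpoonup|u|^{p-2}u\ \text{ in }L^{p/(p-1)},\qquad G_j:=|V_j-V_u|\rightharpoonup0\ \text{ in }L^\nu .$$

Passing to the limit in (7) and using density shows that $u$ solves (1). Fatou's lemma gives $E(u)\le\int W^\nu$. Moreover,

$$\int G_jz^2\to0\qquad\text{for every fixed }z\in H.\tag{9}$$

Suppose that $m(u)>k$. By density, the form $\|z\|^2-\int(\lambda+V_u)z^2$ is negative definite on a $(k+1)$-dimensional subspace of some $X_{j_0}$. By (9), the same holds on that subspace with $V_j$ in place of $V_u$, for large $j$. This contradicts Step 2. So $m(u)\le k$.

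*Step 4: the index carried by the defect.* By (BL) and (7),

$$\int G_j^\nu=\int V_j^\nu-\int V_u^\nu+o(1)\le(p-1)^\nu\Big(\int W^\nu-E(u)\Big)+o(1).\tag{10}$$

Fix $t\in(0,1)$. Let $A$ be obtained from $T_{\lambda+V_u}$ by replacing its eigenvalues $\ge1$ by zero. Let $B_j$ be obtained from $T_{G_j}$ by replacing its eigenvalues $\ge t$ by zero. Then $\|A\|<1$ by compactness, and $\|B_j\|\le t$.

By (9), $\|B_j^{1/2}z\|^2\le\int G_jz^2\to0$ for each $z$. Since $A^{1/2}$ is compact, it follows that $\|B_j^{1/2}A^{1/2}\|\to0$.

Define $S_j:H\oplus H\to H$ by $S_j(x,y)=A^{1/2}x+B_j^{1/2}y$. Then

$$S_jS_j^*=A+B_j,\qquad S_j^*S_j=\begin{pmatrix}A&A^{1/2}B_j^{1/2}\\B_j^{1/2}A^{1/2}&B_j\end{pmatrix}.$$

These two operators have the same norm. So for large $j$,

$$\|A+B_j\|\le\max\{\|A\|,t\}+\|B_j^{1/2}A^{1/2}\|<1 .$$

In defining $A$ and $B_j$ we removed $m^*(u)$ and $n(G_j/t)$ eigenvalues, respectively. If $z\ne0$ is orthogonal to all the corresponding eigenvectors, then

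$$\int(\lambda+V_j)z^2\le\int(\lambda+V_u+G_j)z^2=\langle(A+B_j)z,z\rangle<\|z\|^2 .$$

Together with (8) and (3), this gives

$$k\le n(\lambda+V_j)\le m^*(u)+n(G_j/t)\le m^*(u)+Lt^{-\nu}\int G_j^\nu .$$

Let $j\to\infty$, use (10), and then let $t\to1$. This proves (6). ∎

**Corollary 5.** *Let $\lambda>0$. If some $0\le W\in L^\nu(\Omega)$ satisfies*

$$n(\lambda+W)-n(\lambda)>\Theta\int W^\nu,$$

*then (1) has a solution with $0<E(u)\le\int W^\nu$.*

**Proof.** Apply Proposition 4 with $k=n(\lambda+W)$. Since $m^*(0)=n(\lambda)$, the function $u=0$ violates (6). ∎

## 4. Proof of Theorem 2

It suffices to prove the following claim and apply it repeatedly, starting from $\varepsilon_0=1$.

> For every $\varepsilon>0$ there is $\varepsilon'>0$ such that, for all large $\lambda$, problem (1) has a solution with $\varepsilon'\lambda^\nu\le E(u)<\varepsilon\lambda^\nu$.

Since $\nu>1$, we can fix $\delta>0$ so small that

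$$|\Omega|\delta^\nu<\varepsilon,\qquad\Theta\delta^\nu<\omega(\nu-1)\delta .$$

Take $W=\delta\lambda$ and $k=n((1+\delta)\lambda)$. By (4), $k>n(\lambda)$ for large $\lambda$. Proposition 4 gives a solution $u$ with

$$E(u)\le|\Omega|\delta^\nu\lambda^\nu<\varepsilon\lambda^\nu.$$

By (6), (4) and the inequality $(1+\delta)^\nu\ge1+\nu\delta$, for large $\lambda$ we have

$$m^*(u)\ge\big(\omega(1+\nu\delta)-\Theta\delta^\nu+o(1)\big)|\Omega|\lambda^\nu\ge(1+\delta)\,\omega|\Omega|\lambda^\nu .$$

Fix $t\in(0,1)$ with $(1-t)^{-\nu}<1+\delta/2$. By (2), (3) and (4), for large $\lambda$ we also have

$$m^*(u)\le n\Big(\frac\lambda{1-t}\Big)+n\Big(\frac{V_u}t\Big)\le\Big(1+\frac\delta2\Big)\omega|\Omega|\lambda^\nu+\Theta t^{-\nu}E(u).$$

Comparing the two bounds proves the claim with $\varepsilon'=\delta t^\nu\omega|\Omega|/(2\Theta)$. ∎

## 5. Proof of Theorem 1

From now on $s=1$ and $\nu=N/2$. We apply Corollary 5 with $W$ supported in one well-chosen cube. For a bounded open set $O$, let $n_O(t)$ be the number of its Dirichlet eigenvalues $\le t$.

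*Step 1: constants depending only on $N$.* Choose $\delta\in(0,1)$ and then $\theta\in(0,1)$ such that

$$\Theta\delta^\nu<\omega\delta,\qquad\theta^N(1+\delta)^\nu>1+\delta .$$

Let $Q=(-\frac12,\frac12)^N$ and $Q'=\theta Q$. Take $\beta\in C_c^\infty(Q)$ equal to $\pi/2$ on $Q'$, and put

$$\chi=\cos\beta,\qquad\eta=\sin\beta,\qquad e=|\nabla\chi|^2+|\nabla\eta|^2,\qquad e_0=\max e .$$

Then $\chi^2+\eta^2=1$ and $\chi=0$ on $Q'$. Both $\eta$ and $e$ have compact support in $Q$.

By Weyl's law on cubes,

$$\lim_{\Lambda\to\infty}\frac{n_{Q'}((1+\delta)\Lambda-1)-n_Q(\Lambda+e_0)}{\Lambda^\nu}=\omega\big(\theta^N(1+\delta)^\nu-1\big)>\Theta\delta^\nu .$$

So we can fix $\Lambda\ge e_0/\delta$ for which $d:=n_{Q'}((1+\delta)\Lambda-1)$ satisfies

$$d-n_Q(\Lambda+e_0)>\Theta(\delta\Lambda)^\nu.\tag{11}$$

By density, there is a $d$-dimensional space $F\subset C_c^\infty(Q')$ on which the form $\int\big(|\nabla f|^2-(1+\delta)\Lambda f^2\big)$ is negative definite. Since $F$ is finite-dimensional and consists of smooth functions, there is $\rho>0$ such that

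$$\int|\nabla(\psi f)|^2<(1+\delta)\Lambda\int(\psi f)^2\quad\text{whenever }f\in F\setminus\{0\}\text{ and }\|\psi-1\|_{H^1(Q)}\le\rho.\tag{12}$$

Set

$$C_N=\max\{5\Lambda/\rho^2,\ (\delta\Lambda)^\nu\}.$$

*Step 2: choice of the cube.* Let $\lambda\ge C_N\lambda_1(\Omega)$. The scaling $u\mapsto r^{(N-2)/2}u(r\,\cdot)$ replaces $(\Omega,\lambda)$ by $(r^{-1}\Omega,r^2\lambda)$. It preserves both $E(u)$ and $\lambda/\lambda_1$. We may therefore assume that

$$\lambda=\Lambda,\qquad\lambda_1=\lambda_1(\Omega)\le\rho^2/5.$$

Let $\phi$ be a first eigenfunction of $\Omega$. The integrals of $|\nabla\phi|^2-\lambda_1\phi^2$ over the integer translates of $Q$ sum to zero. So this integral is nonpositive on some cube where $\phi$ does not vanish identically. After translating $\Omega$, we may assume that this cube is $Q$.

Let $\psi$ be a multiple of $\phi$ with $\|\psi\|_{L^2(Q)}=1$ and mean value $\bar\psi\ge0$ on $Q$. Poincaré's inequality on the unit cube gives

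$$|1-\bar\psi|\le\|\psi-\bar\psi\|_{L^2(Q)}\le\|\nabla\psi\|_{L^2(Q)}\le\sqrt{\lambda_1}.$$

Hence $\|\psi-1\|^2_{H^1(Q)}\le5\lambda_1\le\rho^2$.

Put

$$W=\delta\Lambda\mathbf 1_{Q\cap\Omega},\qquad q_W(v)=\int\big(|\nabla v|^2-(\Lambda+W)v^2\big).$$

The space $Y_1=\psi F$ lies in $H^1_0(\Omega)$. By (12), it has dimension $d$ and $q_W\le0$ on it. Its elements have compact support in $Q'$.

*Step 3: test functions vanishing on $Q'$.* Consider the span of the eigenfunctions of $\Omega$ with eigenvalue $\le\Lambda$. Let $X$ consist of those $v$ in this span for which $\eta v$ is $L^2$-orthogonal to all Dirichlet eigenfunctions of $Q$ with eigenvalue $\le\Lambda+e_0$. Then

$$\dim X\ge n(\Lambda)-n_Q(\Lambda+e_0).$$

Define $q_e$ like $q_W$, with $e$ in place of $W$. Expanding the gradients and using $\chi^2+\eta^2=1$ gives the IMS localization formula

$$q_e(\chi v)+q_e(\eta v)=\int\big(|\nabla v|^2-\Lambda v^2\big)\le0\qquad(v\in X).\tag{13}$$

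Since $\eta v\in H^1_0(Q)$, the orthogonality conditions imply that $q_e(\eta v)>0$ unless $\eta v=0$. Since $W\ge e$ on $\Omega$, formula (13) gives

$$q_W(\chi v)\le q_e(\chi v)\le0\qquad(v\in X).$$

If $v\in X$ and $\chi v=0$, then (13) forces $\eta v=0$, so $v=0$. Therefore $Y_2=\chi X\subset H^1_0(\Omega)$ has the same dimension as $X$, and $q_W\le0$ on $Y_2$. The elements of $Y_2$ vanish on $Q'$.

*Step 4: conclusion.* Because of their supports, $Y_1$ and $Y_2$ are linearly independent and $q_W$-orthogonal. So $q_W\le0$ on $Y_1\oplus Y_2$. By (11),

$$n(\Lambda+W)-n(\Lambda)\ge d-n_Q(\Lambda+e_0)>\Theta(\delta\Lambda)^\nu\ge\Theta\int W^\nu .$$

Corollary 5 gives a solution with $0<E(u)\le(\delta\Lambda)^\nu\le C_N$. ∎

## 6. Proof of Theorem 3

We will apply Proposition 4 for every admissible $k$. A very degenerate solution could satisfy (6) for many values of $k$, so we first bound the kernel of the linearized equation. Put

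$$\kappa=\min\{N/2,\,2\}.$$

**Lemma 6.** *Let $D\subset\mathbb R^N$, $N\ge3$, be bounded and open. Suppose that*

$$\Sigma=\{x\in D:\operatorname{dist}(x,\partial D)\le2\}$$

*is covered by $M$ of the cubes $Q_j=j+[-\frac12,\frac12]^N$, $j\in\mathbb Z^N$. Let $0<\varepsilon\le\frac12$, and let $V\ge0$ satisfy $\int_DV^{N/2}\le\varepsilon^{N/2}|D|$. Then*

$$\dim\{\phi\in H^1_0(D):-\Delta\phi=(1+V)\phi\}\le C\big(\varepsilon^\kappa|D|+M|\log\varepsilon|^N\big),$$

*where $C$ depends only on $N$.*

**Proof.** All constants in this proof depend only on $N$. Complexify the kernel and multiply its elements by $e^{x_1}$. Call the resulting space $K$; its complex dimension is the dimension we want to bound. We will impose the stated number of linear conditions on $v\in K$ and show that they force $v=0$.

Testing the equation for $\phi=e^{-x_1}v$ with $e^{x_1}\bar z$ gives

$$b(v,z):=\int_{\mathbb R^N}\big(\nabla v\cdot\nabla\bar z+2(\partial_1v)\bar z-2v\bar z\big)=\int_DVv\bar z\qquad(z\in H^1_0(D)).\tag{14}$$

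On $H^1(\mathbb R^N)$, the form $b$ has the Fourier symbol

$$\tau(\xi)=|\xi|^2-2+2i\xi_1 .$$

The purpose of the conjugation is that the zero set of $\tau$ has codimension two.

Let $U$ be the unitary Fourier multiplier whose symbol is $\tau/|\tau|$ for $|\xi|<2$ and $1$ for $|\xi|\ge2$. Define

$$a(\xi)=\varepsilon+\begin{cases}|\tau(\xi)|,&|\xi|<2,\\|\xi|^2-2,&|\xi|\ge2,\end{cases}\qquad[f]^2=\int a|\hat f|^2 .$$

Then

$$[Uv]=[v],\qquad[v]^2=\varepsilon\|v\|_2^2+\operatorname{Re}b(v,Uv),\qquad[v]^2\ge\frac\varepsilon5\|v\|_{H^1}^2.\tag{15}$$

*First set of conditions.* The set $\{a<t\}$ is empty for $t\le\varepsilon$. For $\varepsilon<t\le1$ it lies in $\{|\xi_1|<t/2,\ \big||\xi|^2-2\big|<t\}$, which has measure at most $Ct^2$. For $t\ge1$ its measure is at most $Ct^{N/2}$. Hence

$$\Gamma(a)\le C\varepsilon^{\kappa-N/2}.$$

Apply (C) with $G=8(V+\varepsilon)\mathbf 1_D$, for which $\int G^{N/2}\le C\varepsilon^{N/2}|D|$. Impose the resulting conditions on both $v$ and $Uv$. These are at most $C\varepsilon^\kappa|D|$ linear conditions on $v$, and they give

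$$\int_D(V+\varepsilon)\big(|v|^2+|Uv|^2\big)\le\tfrac14[v]^2.\tag{16}$$

The function $Uv$ need not belong to $H^1_0(D)$, so we cut it off. Set

$$g=Uv-v,\qquad\zeta(x)=\min\{1,(\operatorname{dist}(x,\mathbb R^N\setminus D)-1)_+\},\qquad z=v+\zeta g .$$

The function $\zeta$ is 1-Lipschitz, has compact support in $D$, and equals $1$ on $D\setminus\Sigma$. Thus $z\in H^1_0(D)$ and $Uv=z+(1-\zeta)g$.

Since $z=(1-\zeta)v+\zeta Uv$, we have $|v||z|\le|v|^2+|Uv|^2$. The integrand of $b(v,(1-\zeta)g)$ vanishes almost everywhere outside $\Sigma$. Therefore (14)–(16) give

$$[v]^2=\varepsilon\|v\|_2^2+\operatorname{Re}\int_DVv\bar z+\operatorname{Re}b(v,(1-\zeta)g)\le\tfrac14[v]^2+C\|v\|_{H^1}\|g\|_{H^1(\Sigma)},$$

where $\|g\|_{H^1(\Sigma)}^2=\int_\Sigma(|g|^2+|\nabla g|^2)$. By the last inequality in (15),

$$\varepsilon\|v\|_{H^1}\le C\|g\|_{H^1(\Sigma)}.\tag{17}$$

*Second set of conditions.* The Fourier transform of $g$ is supported in $\{|\xi|\le2\}$, so $g$ is entire. Also $\|g\|_2\le2\|v\|_2$.

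Let $J$ be the set of centres of the $M$ cubes, and let $\ell\ge1$ be an integer. Impose

$$\partial^\alpha g(j)=0\qquad(j\in J,\ |\alpha|\le\ell).$$

These are at most $M(\ell+1)^N$ linear conditions on $v$.

Let $f$ be $g$ or one of its first derivatives, so that $\|f\|_2\le4\|v\|_2$. The support of $\hat f$ lies in $\{|\xi|\le2\}\subset(-\pi,\pi)^N$. Parseval's identity for Fourier series therefore gives

$$\sum_{j\in\mathbb Z^N}|\partial^\alpha f(j)|^2=\|\partial^\alpha f\|_2^2\le4^{|\alpha|}\|f\|_2^2 .$$

Expand $f$ in its Taylor series at each $j\in J$, and apply Minkowski's inequality:

$$\Big(\sum_{j\in J}\sup_{Q_j}|f|^2\Big)^{1/2}\le\sum_{|\alpha|\ge\ell}\frac{2^{-|\alpha|}}{\alpha!}\Big(\sum_{j\in J}|\partial^\alpha f(j)|^2\Big)^{1/2}\le\|f\|_2\sum_{|\alpha|\ge\ell}\frac1{\alpha!}\le2^{-\ell}e^{2N}\|f\|_2 .$$

With (17), this gives $\varepsilon\|v\|_{H^1}\le C_02^{-\ell}\|v\|_2$ for a constant $C_0=C_0(N)$. Choose $\ell\le C|\log\varepsilon|$ such that $C_02^{-\ell}<\varepsilon$. Then $v=0$. Adding the two numbers of conditions proves the lemma. ∎

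**Proof of Theorem 3.** Constants may now depend on $\Omega$. Let $\mu=\sqrt\lambda$ be large, and define $\delta>0$ by

$$\delta^\kappa=\mu^{-1}(\log\mu)^N .$$

Then $\delta\to0$ and $\delta\mu/\log\mu\to\infty$ as $\mu\to\infty$. By (5), the set

$$I=\{k\in\mathbb Z:n(\lambda)<k\le n((1+\delta)\lambda)\}$$

has at least $c\,\delta\mu^N$ elements.

For each $k\in I$, apply Proposition 4 with $W=\delta\lambda$. Since $\delta^{N/2}\le\delta^\kappa$, we obtain a solution $u_k$ with

$$E(u_k)\le\delta^{N/2}\mu^N|\Omega|,\qquad m(u_k)\le k\le m^*(u_k)+C\delta^\kappa\mu^N.\tag{18}$$

Put $D=\mu\Omega$ and $V(y)=\lambda^{-1}V_{u_k}(y/\mu)$. Then

$$\int_DV^{N/2}=(p-1)^{N/2}E(u_k)\le\big((p-1)\delta\big)^{N/2}|D| .$$

So Lemma 6 applies with $\varepsilon=(p-1)\delta$. Since $\partial\Omega$ is Lipschitz, we can take $M\le C\mu^{N-1}$. Thus

$$m^*(u_k)-m(u_k)\le C\big(\delta^\kappa\mu^N+\mu^{N-1}(\log\mu)^N\big)\le C\delta^\kappa\mu^N .$$

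Combining this with (18) gives

$$m(u_k)\le k\le m(u_k)+C\delta^\kappa\mu^N .$$

Since $m(u)=m(-u)$, a given pair $\pm u$ can occur as $\pm u_k$ for at most $C\delta^\kappa\mu^N$ values of $k$. The same holds for the zero solution. Hence

$$\mathcal N(\lambda)+1\ge c\,\delta^{1-\kappa}=c\Big(\frac\mu{(\log\mu)^N}\Big)^{1-1/\kappa}.$$

The exponent $1-1/\kappa$ is $1/3$ for $N=3$ and $1/2$ for $N\ge4$. Substituting $\mu=\sqrt\lambda$ proves the theorem. ∎
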